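# The Deser–Schwimmer problem for submanifolds and CR manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the conformally invariant curvature integrals of submanifolds in all dimensions and codimensions, proving a conjecture of Case, Graham, Kuo, Tyrrell and Waldron. We also classify defect Weyl anomalies and the global conformal invariants of manifolds with boundary. We then prove the CR analogue of the Deser–Schwimmer conjecture and solve Hirachi's classification problem for secondary CR invariants in every dimension. In codimension zero the method gives a short proof of Alexakis' theorem.

## 1. Introduction

Deser and Schwimmer [DS] conjectured that a Riemannian scalar with conformally invariant integral is the sum of a multiple of the Pfaffian, a local conformal invariant and a divergence. Alexakis proved this in a monograph and a series of papers [A]. Boulanger [B] and Boulanger, François and Lazzarini [BFL] studied Weyl anomalies and global invariants by descent equations. We solve the corresponding problems for submanifolds and for CR manifolds.

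### Submanifolds

Let $Y^k$ be an oriented submanifold of an oriented Riemannian manifold $(X^n,g)$, with second fundamental form $L$. A *natural scalar* is a linear combination of complete contractions of tangential and normal components of the tensors $\nabla^j\mathrm{Rm}$ and $\overline\nabla^jL$. The volume forms of $TY$ and $NY$ may be used, and the scalar is *even* if they are not.

A natural scalar $W$ is a *local conformal invariant* if $W\,dA$ is unchanged under $g\mapsto e^{2\Upsilon}g$. Let $\mathrm{Pf}$ be the Pfaffian of the induced metric, with $\mathrm{Pf}=0$ for odd $k$.

**Theorem A.** *Let $2\le k\le n$ and $n\ge3$. Let $I$ be a natural scalar such that $\int_YI\,dA$ is conformally invariant for all closed $Y$. Then*
$$I=c\,\mathrm{Pf}+W+\operatorname{div}V,$$
*where $c$ is a constant, $W$ is a local conformal invariant and $V$ is a natural tangent vector field. If $I$ is even, $W$ and $V$ can be taken even.*

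For even $I$ and even $k<n$, this is Conjecture 1.1 of [CGKTW], proved there for $k=2,4$. Earlier special cases are in [MN]. The recent paper [CKLTY] obtains the intended application to renormalized area by another route and leaves the conjecture open. The case $k=n$ contains Alexakis' theorem, which we do not use.

A *consistent anomaly* is a natural density $a(\Upsilon)$ on $Y$ with three properties: it is invariant under constant rescalings of $g$, it is a linear differential operator in $\Upsilon\in C^\infty(X)$, and $\delta_{\Upsilon_1}\int_Ya(\Upsilon_2)$ is symmetric. Here $\delta_\Upsilon$ is the conformal variation.

**Theorem B.** *Let $k,n$ be as above.*

1. *Every consistent anomaly equals $\Upsilon(c\,\mathrm{Pf}+W)\,dA$, modulo divergences and variations of natural counterterms.*
2. *Every conformally invariant functional $\int_XI+\int_{\partial X}I'$ of compact $n$-manifolds with boundary, with natural integrands, equals $c\,\chi(X)+\int_XW+\int_{\partial X}W'$.*

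*Here $W,W'$ are local conformal invariants.*

Part 1 was known for $k=n$ [B] and for defects of low dimension, up to four [CHORS].

### CR manifolds

CR manifolds $M^{2n+1}$ are integrable and strictly pseudoconvex. A *pseudohermitian scalar* is a linear combination of complete contractions of the Tanaka–Webster curvature and torsion of a contact form $\theta$ and their covariant derivatives. Put $dv=\theta\wedge(d\theta)^n$. A *local CR invariant* is such a scalar $W$ with $W\,dv$ independent of $\theta$.

**Theorem C.** *If $\int_MI\,dv$ is independent of $\theta$ on every closed CR manifold of dimension $2n+1$, then $I$ is a local CR invariant plus a divergence.*

Ponge [P] asked for such a theorem. Dimension three was treated in [BHR].

A contact form is *pseudo-Einstein* if it is locally volume-normalized by a closed section of the canonical bundle [L, H2]. A pseudohermitian scalar $I$ of such forms is *secondary* if $I\,dv$ is invariant under constant rescalings and its integral over closed $M$ does not depend on the pseudo-Einstein form.

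Hirachi [H2] conjectured that every secondary scalar is a multiple of the $Q'$-curvature plus a local CR invariant plus a divergence. He proved this for $n=1$. It is false for every $n\ge2$ [CG, RS, CT]. Marugame [M2] showed that for $n=2$ one further integral is needed. To my knowledge no classification was known for $n\ge3$.

**Theorem D.** *For every $n\ge1$ there is a canonical isomorphism*
$$\frac{\{\text{secondary scalars}\}}{\{\text{local CR invariants}\}+\{\text{divergences}\}}\otimes\mathbb C\;\cong\;\mathbb C[c_1,\dots,c_n]_n,\qquad \deg c_i=i.$$
*The scalar corresponding to $P$ is the transgression (10) of $c_1P$. In particular, the dimension of the quotient is the number of partitions of $n$.*

For $n=1,2$ the dimensions are $1,2$, in agreement with Hirachi and Marugame.

### Method

We keep the descent of [B, BFL] and linearize at the flat model. Each obstruction then lies in the cohomology of the special conformal transformations, with coefficients in polynomials of linearized fields. In the relevant weights these fields form self-dual modules. Self-duality exchanges special conformal transformations with translations, whose cohomology is computed by the Poincaré lemma and Kostant's theorem. The CR case also needs a hard Lefschetz property and, for Theorem D, Gelfand–Fuchs cohomology.

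## 2. Algebraic tools

We use complex coefficients throughout. The real statements follow by taking real parts.

Let $\mathfrak g=\mathfrak g_-\oplus\mathfrak g_0\oplus\mathfrak g_+$ be the symmetry algebra of a flat model, graded by the dilation. Our modules $N$ are spaces of polynomial fields, graded by the dilation eigenvalue, which we call the *weight*. Weights are bounded below, weight spaces $N_m$ are finite-dimensional, and $\mathfrak g_-$ lowers the weight. We write $N^*$ for the graded dual and also say that $(N_m)^*$ has weight $m$.

**Shapiro's lemma.** Let $\mathfrak b\subset\mathfrak n$ be nilpotent Lie algebras. Let $\Gamma$ be the space of polynomial sections of a homogeneous bundle over $\exp\mathfrak n/\exp\mathfrak b$ with fibre $U$. For every locally nilpotent $\mathfrak n$-module $X$,
$$H^*(\mathfrak n;\Gamma\otimes X)=H^*(\mathfrak b;U\otimes X).$$
If $\mathfrak b=0$ we call $\Gamma$ *cofree*, and the cohomology vanishes in positive degrees. An exact sequence $0\to F\to\Gamma_1\to\dots\to\Gamma_r\to N\to0$ with cofree $\Gamma_i$ therefore gives
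$$H^q(\mathfrak n;N\otimes X)\cong H^{q+r}(\mathfrak n;F\otimes X),\qquad q\ge1.\tag{1}$$

**Kostant's theorem** [K, CS]. Let $\mathfrak n$ be the nilradical of a parabolic subalgebra of a reductive Lie algebra. Each irreducible module of the Levi factor occurs at most once in $\bigoplus_{F,j}H^j(\mathfrak n;F)$, where $F$ runs over the finite-dimensional irreducible modules. We also use the weights of $H^2(\mathfrak g_-;\mathfrak g)$. They are $2$ in conformal dimension at least four, $3$ in conformal dimension three, and $1,2$ in CR dimension $n\ge2$.

Let $\tau$ be the involution of $\mathfrak g$ given by the inversion $x\mapsto x/|x|^2$ in the conformal case and by $\xi\mapsto-\xi^t$ in the CR case. It exchanges $\mathfrak g_\pm$, and twisting by $\tau$ takes each irreducible $\mathfrak g_0$-module of the CR case, or tensor module of the conformal case, to its dual.

**Lemma 1.** *Let $N$ have lowest weight $m_0$. Suppose that $N^{\mathfrak g_-}=N_{m_0}$, and that $N^*$ has no nonzero $\mathfrak g_+$-invariant of weight strictly between $m_0$ and $m_1$. Then there is a graded map $\beta:N^*\to N$, with $\beta(\xi v)=\tau(\xi)\beta(v)$, which is bijective in weights below $m_1$.*

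*Proof.* By the first hypothesis, $N^*$ is generated by its lowest weight space. It is thus a quotient of the generalized Verma module on that space, by a submodule that vanishes in weight $m_0$.

Choose a $\tau$-equivariant isomorphism $(N_{m_0})^*\to N_{m_0}$. It extends to the Verma module. A graded submodule of $N$ that vanishes in weight $m_0$ is zero, so the extension factors through $N^*$. Vectors of least weight in $\ker\beta$ are $\mathfrak g_+$-invariant. Hence $\beta$ is injective below $m_1$, and it is bijective there by counting dimensions. ∎

In the conformal case we choose $\beta$ equivariant under the full orthogonal group.

## 3. Submanifolds

Reversing the orientation of $TY$ or $NY$ preserves our hypotheses. We may therefore assume that the integrand has a definite parity under each reversal. Averaging gives the terms of the decomposition the same parities. Until §3.6, the integrand is independent of the orientation of $TY$. Put $K=O(k)\times SO(n-k)$.

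### 3.1 The double complex

Let $\mathcal K^{p,q}$ be the space of natural $p$-forms $\alpha(g;\Upsilon_1,\dots,\Upsilon_q)$ on $Y$, twisted by the orientation line, such that:

- $\alpha$ is an alternating multilinear differential operator in the $\Upsilon_i\in C^\infty(X)$;
- $\alpha$ is invariant under constant rescalings of $g$;
- $\alpha$ vanishes if some $\Upsilon_i$ is constant.

The exterior derivative $d$ commutes with the differential
$$(s\alpha)(\Upsilon_0,\dots,\Upsilon_q)=\sum_i(-1)^i\,\delta_{\Upsilon_i}\alpha(\Upsilon_0,\dots,\widehat{\Upsilon_i},\dots,\Upsilon_q).$$

In Fermi coordinates, $Y=\mathbb R^k\subset\mathbb R^n$ and $g=g_0+h$, where $h$ satisfies linear conditions. Let $\Sigma$ be the space of polynomial $h$ satisfying them. By Weyl's invariant theory, natural tensors are the equivariant polynomials in the Taylor coefficients of $h$ (see [GK]).

Let $\mathfrak a=\mathrm{Pol}(\mathbb R^n)/\text{constants}$, identified with the polynomials vanishing at $0$. Taylor coefficients of order $j$ have weight $j$. With $\Lambda^p=\Lambda^p\mathbb R^k$ and a subscript for the weight,
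$$\mathcal K^{p,q}=(\mathcal C^q_p\otimes\Lambda^p\otimes\det)^K,\qquad\mathcal C^q=\operatorname{Sym}\Sigma^*\otimes\Lambda^q\mathfrak a^*.$$

### 3.2 Linearized fields

Let $\mathcal X$ and $\mathcal S$ be the polynomial vector fields and symmetric 2-tensors on $\mathbb R^n$. Let $\mathcal S_0$ be $\mathcal S$ modulo pure trace tensors. Let $N'$ and $N$ be the quotients of $\mathcal S$ and $\mathcal S_0$ by the tensors $\mathcal L_\xi g_0$ with $\xi$ tangent to $\mathbb R^k$. Then $\Sigma\cong N'$, and $N$ is the cokernel of
$$\mathfrak a\to N',\qquad\Upsilon\mapsto2\Upsilon g_0.\tag{2}$$

The algebra $\mathfrak g=\mathfrak{so}(k+1,1)\subset\mathfrak{so}(n+1,1)$ acts on $N$. Its subalgebra $\mathfrak g_-$ of tangential translations also acts on $N'$ and $\mathfrak a$. By Liouville's theorem, the kernel of (2) consists of the tangential linear functions. These are the conformal factors of the fields in $\mathfrak g_+$, and we identify the kernel with $\mathfrak g_+$.

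Dividing by all vector fields gives an exact sequence $0\to N^{(1)}\to N\to N^{(2)}\to0$, where
$$\begin{gathered}0\to T\otimes\mathbb R^{n-k}\to\mathrm{Pol}(\mathbb R^k)\otimes\mathbb R^{n-k}\to N^{(1)}\to0,\\ 0\to\mathfrak{so}(n+1,1)\to\mathcal X\to\mathcal S_0\to N^{(2)}\to0\end{gathered}\tag{3}$$
are exact. The middle term of the first line is the space of normal components along $\mathbb R^k$ of vector fields. The subspace $T=\langle1,x^1,\dots,x^k,|x|^2\rangle$, which comes from the conformal Killing fields, is the standard representation of $\mathfrak g$.

The module $N'$ has the same description, with $T$, $\mathfrak{so}(n+1,1)$, $\mathcal S_0$ replaced by the affine functions, the Euclidean Killing fields and $\mathcal S$. All the middle terms are cofree over $\mathfrak g_-$.

### 3.3 The rows

The next statement is a variant of a theorem of Gilkey [G].

**Proposition 2.** *For every $q\ge0$, the complex $(\mathcal K^{*,q},d)$ is exact in degrees $p<k$.*

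*Proof.* Filter by the degree in $h$. This filtration is finite. On leading terms, $d$ is the flat exterior derivative. The dual of the graded complex of degree $e$ is therefore the $K$-invariant part of weight $k$ in
$$C^j(\mathfrak g_-;\operatorname{Sym}^eN'\otimes\Lambda^q\mathfrak a),\qquad j=k-p\ge1.$$

The coefficient module is filtered by direct summands of the modules $(N'^{(1)})^{\otimes a}\otimes(N'^{(2)})^{\otimes b}\otimes\mathfrak a^{\otimes q}$. By (1), their $j$-th cohomology is $H^{j+a+2b+q}(\mathfrak g_-;F')$. Here $F'$ is the tensor product of $a$ spaces of affine normal fields and $b$ spaces of Killing fields.

All weights of $F'$ are at most $0$. A cochain of weight $k$ must therefore have degree $k$, with coefficients in
$$(\mathbb R^k\otimes\mathbb R^{n-k})^{\otimes a}\otimes\mathfrak{so}(n)^{\otimes b}.$$
These tensors have at most $a+2b\le k-j<k$ tangential indices, so they contain no copy of the representation $\det$ of $O(k)$. Hence there is no nonzero invariant cochain. ∎

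**Lemma 3.** *If $q\ge1$ and $\alpha\in\mathcal K^{k,q}$ always integrates to zero, then $\alpha\in d\mathcal K^{k-1,q}$.*

*Proof.* Integrate by parts to remove the tangential derivatives from $\Upsilon_1$ and from its symmetrized normal derivatives. These are arbitrary tensor fields along $Y$, and every finite jet occurs on a closed submanifold. So the remaining terms vanish. After alternating, $\alpha=db$ with $b$ natural, although $b$ need not vanish on constants.

The form $b(1,\cdot)\in\mathcal K^{k-1,q-1}$ is closed. By Proposition 2 it equals $dc$. Then
$$b-d\sum_i(-1)^{i-1}\Upsilon_i\,c(\dots,\widehat{\Upsilon_i},\dots)$$
vanishes on constants and has differential $\alpha$. ∎

### 3.4 The columns

**Proposition 4.** *Let $q\ge1$ and $p+q\in\{k,k+1\}$. Then $H^q(\mathcal K^{p,*},s)=0$, unless $p=q=k/2$. In that case its dimension is at most one.*

*Proof.* **Step 1: linearization.** The differential $s$ is a weight-preserving derivation of $\mathcal C$. Filter $\mathcal C$ by the total degree in $h$ and $\Upsilon$. The linear part of $s$ is the Koszul differential dual to (2), so
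$$E_1=\operatorname{Sym}N^*\otimes\Lambda\mathfrak g_+^*.$$

The next differential vanishes on $\mathfrak g_+^*$, which has weight one. For $\ell\in N^*$ we have
$$(s\ell)(h;\Upsilon)=\ell(2\Upsilon g+\mathcal L_\xi g)=\ell(2\Upsilon h+\mathcal L_\xi h),$$
where $\xi=\xi(h,\Upsilon)$ restores Fermi coordinates. If $\Upsilon$ lies in the kernel of (2), then $\xi(0,\Upsilon)$ is the corresponding special conformal field. Thus the quadratic part of $s\ell$ is the natural action of $\mathfrak g_+$, and
$$E_2=H^*(\mathfrak g_+;\operatorname{Sym}N^*).$$

Put $Z=(N^{(1)})^{\otimes a}\otimes(N^{(2)})^{\otimes b}$. It suffices to bound the multiplicity of $\Lambda^p\otimes\det$ in the weight $p$ part of $H^q(\mathfrak g_+;Z^*)$.

**Step 2: self-duality.** Invariants of $\mathfrak g_+$ in the dual of a space of polynomial fields correspond to conformally invariant differential operators on flat space. These are classified ([BC]; see also [GH]). We need two cases of the list of operators of positive order.

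- On densities of conformal weight one in dimension $k$, there is the trace-free Hessian and, for even $k$, $\Delta^{k/2+1}$. For $k=2$ this follows directly from $\mathfrak{so}(4,\mathbb C)=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$.
- On trace-free metric perturbations in dimension $n$, there is the linearized Weyl tensor (the Cotton tensor if $n=3$) and, for even $n$, the linearized obstruction tensor, of order $n$.

The translation invariants of $N^{(1)}$ are the classes of quadratic polynomials. The $\mathbb R^n$-invariants of $N^{(2)}$ lie in a single weight, by (3) and the stated weights of $H^2$. Apply Lemma 1 to $N^{(1)}$ over $\mathfrak g$ and to $N^{(2)}$ over $\mathfrak{so}(n+1,1)$. The resulting maps $\beta$ are bijective in weights $\le k$ and $<n$ respectively.

Cochains of weight $p$ in degrees $q-1,q,q+1$ have coefficients of weight at most $p-q+1\le k$. Consequently there is a $K$-isomorphism
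$$H^q(\mathfrak g_+;Z^*)_p\cong H^q(\mathfrak g_-;Z)_p,$$
except possibly when $p=k=n$, $q=1$ and $Z=N^{(2)}$.

In that exceptional case a cochain is a gauge-invariant, $O(n)$-equivariant linear operator from $h$ to vectors. Its symbol at a real covector $\zeta\ne0$ is an $O(n-1)$-map $S^2_0(\zeta^\perp)\to\mathbb R^n$. So it vanishes.

**Step 3: Kostant's theorem.** By (1) and (3),
$$H^q(\mathfrak g_-;Z)=H^{q+a+2b}(\mathfrak g_-;F),\qquad F=(T\otimes\mathbb R^{n-k})^{\otimes a}\otimes\big(\Lambda^2(T\oplus\mathbb R^{n-k})\big)^{\otimes b}.$$
As a $\mathfrak g_0$-module, $\Lambda^p\otimes\det$ in weight $p$ is $H^p(\mathfrak g_-;\mathbb C)$. By Kostant's theorem it can occur only if $p=q+a+2b$, and then only in $F^{\mathfrak g}\otimes\Lambda^p$.

Tensors in $F$ have fewer than $\dim T=k+2$ indices in $T$. Their $\mathfrak g$-invariants therefore do not involve the volume form of $T$, and $O(k)$ acts trivially on $F^{\mathfrak g}$. We thus need $\Lambda^p\cong\Lambda^p\otimes\det$, which forces $p=k/2$. Since $q\le p$ and $p+q\ge k$, we get $q=k/2$ and $a=b=0$. The multiplicity is then one. ∎

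### 3.5 Proof of Theorem A and Theorem B(1)

Suppose $I$ has a homogeneous component $I_m$ of weight $m\ne k$. By scaling, its integral vanishes identically. Integration by parts gives $\delta_\Upsilon(I_m\,dA)=db(\Upsilon)$, and taking $\Upsilon=1$ shows that $(k-m)I_m$ is a divergence. We may therefore assume $I\,dA\in\mathcal K^{k,0}$.

By Lemma 3, $s(I\,dA)$ is $d$-exact. By Proposition 2, $I\,dA$ extends to a cocycle of degree $k$ in the total complex. By Proposition 4, the classes of $s$-closed elements of $\mathcal K^{k,0}$ have codimension at most one in the total cohomology, and codimension zero for odd $k$.

These $s$-closed elements are the local conformal invariants. The $(k,0)$-component of a total coboundary is a divergence. Hence the admissible $I$, modulo local invariants and divergences, form a space of dimension at most one, which is zero for odd $k$.

For even $k$, the Pfaffian is a nonzero element of this space. Indeed, its integral over an equator $S^k\subset S^n$ is nonzero, while every local conformal invariant vanishes there. This proves Theorem A for the present parity.

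Now let $a$ be a consistent anomaly. Consistency with one argument equal to $1$ shows that $\int a(1)$ is conformally invariant. So $a(1)=(c\,\mathrm{Pf}+W)\,dA+db$. The anomaly $\Upsilon\,\mathrm{Pf}\,dA$ is consistent, because the conformal linearization of $\mathrm{Pf}\,dA$ is formally self-adjoint. Hence
$$a'(\Upsilon)=a(\Upsilon)-\Upsilon(c\,\mathrm{Pf}+W)\,dA-d(\Upsilon b)$$
is consistent and lies in $\mathcal K^{k,1}$.

As before, $a'$ extends to a total cocycle, now of degree $k+1$. By Proposition 4 this cocycle is a coboundary. Thus $a'\in s\mathcal K^{k,0}+d\mathcal K^{k-1,1}$, as required.

### 3.6 The other parity

If $I$ changes sign with the orientation of $TY$, we again reduce to weight $k$. Then $I\,dA$ is an untwisted natural $k$-form. We show that it is already pointwise invariant.

Each term has $k$ alternated indices. A Taylor coefficient of $h$ carries at most two of them. Those of order one are components of $L$ and carry at most one. Since the orders add up to $k$, each factor has order one or two and carries exactly that many alternated indices.

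By the Bianchi and Codazzi identities, $I\,dA$ is then a contraction of the 1-forms $L^{a\alpha}$ and the ambient curvature forms $R^{AB}$. Here $e^A$ is an adapted orthonormal coframe, $a$ is tangential, $\alpha$ is normal, and $e^\alpha=0$ on $Y$. Up to sign, the conformal variations of these forms are
$$\Upsilon^\alpha e^a\qquad\text{and}\qquad\nabla\Upsilon^A\wedge e^B-\nabla\Upsilon^B\wedge e^A.$$
In each varied term, $e^a$ is contracted with another factor. The term vanishes because $e_a\wedge L^{a\alpha}=0$ and $e_a\wedge R^{aB}=0$.

For an anomaly, the same count gives $a(\Upsilon)=\Upsilon\alpha+d\Upsilon\wedge\alpha'$, with pointwise invariant forms $\alpha,\alpha'$. This equals $\Upsilon(\alpha-d\alpha')$ modulo an exact form. Theorems A and B(1) are proved. ∎

### 3.7 Proof of Theorem B(2)

Theorem A with $k=n$ decomposes $I$. Subtract $\int_XW$, and apply Stokes' theorem and the Chern–Gauss–Bonnet formula with boundary. Up to a multiple of $\chi(X)$, what remains is a conformally invariant integral of a natural scalar over $\partial X$.

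Every finite jet of a cooriented hypersurface occurs on a boundary, so the proof of Theorem A applies with $k=n-1$. Finally, $\chi(\partial X)=2\chi(X)$ for odd $n$. ∎

## 4. CR manifolds

From now on $n$ is the CR dimension.

### 4.1 Background

Let $Q\subset\mathbb C^{n+1}$ be the hyperquadric $\operatorname{Im}w=|z|^2$, where $z$ and $w$ have weights $1$ and $2$. Its complexified symmetry algebra is $\mathfrak g=\mathfrak{sl}_{n+2}$, with blocks $(1,n,1)$ and indices $0,\dots,n+1$. Put $G_0=U(n)\times\mathbb R_+$.

Let $\mathfrak w$ be the polynomial holomorphic vector fields on $\mathbb C^{n+1}$. Let $\mathrm{Pol}$ be the polynomials $f$ on $Q$, regarded as infinitesimal deformations $\operatorname{Im}w=|z|^2+f$. They transform as densities of bidegree $(1,1)$, so constants have weight $-2$. We use the following standard results.

**(a) Normal form** [CM]. There is an exact sequence of $\mathfrak g$-modules
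$$0\to\mathfrak g\to\mathfrak w\oplus\overline{\mathfrak w}\to\mathrm{Pol}\to N\to0.\tag{4}$$
The quotient $N$ is identified with the space of Moser normal forms. Its weights are at least $2$, and at least $4$ if $n=1$.

**(b) Cartan connection** [CM, CS]. The points of the Cartan bundle $\mathcal G\to M$ correspond to formal normal coordinates. The normal form coefficients generate an algebra $A=\operatorname{Sym}N^*$ of natural functions on $\mathcal G$, with augmentation ideal $\mathfrak m$. The constant vector fields of the Cartan connection $\omega$ preserve $\mathfrak m$ and induce the natural $\mathfrak g$-action on $\mathfrak m/\mathfrak m^2=N^*$.

The curvature $\Omega$ has coefficients in $\mathfrak m$ and is of type $(1,1)$ modulo $\theta$. For $n\ge2$, its lowest part, the Chern tensor, identifies $N_2$ with the weight two part of $H^2(\mathfrak g_-;\mathfrak g)$.

Let $\mathcal L\to M$ be the bundle of positive contact forms. Taking the standard contact form of the normal coordinates defines a map $\nu:\mathcal G/U(n)\to J^\infty\mathcal L$. It induces an isomorphism $\mathcal G/U(n)\cong J^1\mathcal L$.

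**(c) Invariant theory** [F, BEG]. Every $U(n)$-invariant and $\mathfrak g_+$-invariant element of $\operatorname{Sym}^dN^*$ of weight $2n+2$ is the leading term of a local CR invariant. Indeed, Bailey, Eastwood and Graham show that it is a combination of complete contractions of linearized ambient curvature tensors. In this weight, the same contractions for Fefferman's ambient metric are CR invariants. See also [H1, §5].

Natural quantities below are smooth in a finite jet and homogeneous under dilation. All normal form coefficients have positive weight, so these quantities are automatically polynomial.

### 4.2 Reduction to the Cartan bundle

We first recall the covariant algebraic Poincaré lemma (cf. [An]).

**Lemma 5.** *Let $\alpha$ be a natural pseudohermitian $p$-form that is a multilinear differential operator in at least one arbitrary function. Suppose that $p<2n+1$ and $d\alpha=0$, or that $p=2n+1$ and $\alpha$ always integrates to zero. Then $\alpha$ has a natural primitive of the same kind.*

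*Proof.* In top degree, integrate by parts. Otherwise, the principal symbol $\sigma(\zeta)$ in the first argument satisfies $\zeta\wedge\sigma=0$. Hence $\sigma=\zeta\wedge\sigma'$, where $\sigma'$ is a constant multiple of $\sum_i\iota_{e_i}\partial\sigma/\partial\zeta_i$. Lift $\sigma'$ to an operator using the Tanaka–Webster connection, subtract its differential, and induct on the order. ∎

Use $\omega$ to regard $\Lambda\mathfrak g^*\otimes A$ as a complex of forms on $\mathcal G$. Let $B$ be the subcomplex of $U(n)$-basic, dilation-invariant forms, and $B_0\subset B$ the subcomplex of $G_0$-basic forms. Both are finite-dimensional, and their coefficients have weight at most $2n+2$.

**Lemma 6.** *If $I$ satisfies the hypothesis of Theorem C, then $I\,dv=(j^1\theta)^*b$ modulo a divergence, for some closed $b\in B^{2n+1}$.*

*Proof.* As in §3.5, we may assume that $I\,dv$ is invariant under constant rescalings. Forms on $J^\infty\mathcal L$ of contact degree $q$ are forms on $M$ that are alternating operators in $q$ variations of $\log\theta$. The exterior derivative is $d\pm s$. Lemma 5 solves the descent equations. Thus $I\,dv$ is the horizontal part of a closed natural form $a$ on $J^\infty\mathcal L$.

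Let $\pi:J^\infty\mathcal L\to J^1\mathcal L$ be the projection. Linear interpolation of $\log\theta$ is a natural homotopy from the identity to $\nu\circ\pi$. So $a-\pi^*\nu^*a$ has a natural primitive. Take $b=\nu^*a$ and pull back by $j^\infty\theta$. ∎

Put $V_d=\operatorname{Sym}^dN^*$, and write $H^*(X)=H^*(\mathfrak g,\mathfrak g_0;X)$. Filtering by powers of $\mathfrak m$ gives
$$\operatorname{gr}^dB_0=C^*(\mathfrak g,\mathfrak g_0;V_d).$$
Define
$$x=-d\omega^0_0,\qquad y=d\omega^{n+1}_{n+1},\qquad\eta=\omega^{n+1}_{n+1}-\omega^0_0.$$
Then $B=B_0\oplus\eta\wedge B_0$ and $d\eta=x+y$. Hence there is an exact sequence
$$H^{2n+1}(V_d)\to H^{2n+1}(\operatorname{gr}^dB)\to H^{2n}(V_d)\xrightarrow{\,x+y\,}H^{2n+2}(V_d).\tag{5}$$

The ring $H^*(\mathbb C)$ is the cohomology of the incidence variety $\mathrm{Fl}\subset\mathbb P^{n+1}\times\mathbb P^{n+1}$. It is generated by $x,y$, which are the two hyperplane classes up to a common constant.

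Let $\mathrm{Inv}^d$ be the space of invariant polynomials of degree $d$ on $\mathfrak g$. Let $\mathcal P_d\subset B_0^{2n}$ be the span of the closed forms
$$\rho(x,y)\,\Phi(\Omega),\qquad\Phi\in\mathrm{Inv}^d,\quad\rho\text{ homogeneous of degree }n-d.$$
We use the same symbols for forms and their leading terms.

**Proposition 7.** *For every $d\ge0$:*

1. *$H^{2n+1}(V_d)$ is spanned by cocycles in $\Lambda^{2n+1}\mathfrak g_-^*\otimes V_d^{\mathfrak g_+}$.*
2. *$H^{2n}(V_d)$ is spanned by $\mathcal P_d$, and $x+y:H^{2n}(V_d)\to H^{2n+2}(V_d)$ is bijective.*

### 4.3 Two lemmas

**Lemma 8.** *For $n\ge2$, Lemma 1 applies to $N$ with $m_0=2$ and $m_1=2n+2$.*

*Proof.* In its action on $\mathbb C^{n+1}$, we have $\mathfrak g_-=\mathfrak b\ltimes\mathfrak t$. Here $\mathfrak t$ consists of the translations, and $\mathfrak b=\langle z^\alpha\partial_w\rangle$ has dimension $n$. Shapiro's lemma gives
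$$H^*(\mathfrak g_-;\mathfrak w\otimes X)=H^*(\mathfrak b;\mathfrak t\otimes X).\tag{6}$$

By (4), $N^{\mathfrak g_-}$ is built from subquotients of $H^0(\mathfrak g_-;\mathrm{Pol})$, $H^1(\mathfrak g_-;\mathfrak w\oplus\overline{\mathfrak w})$ and $H^2(\mathfrak g_-;\mathfrak g)$. Their weights are at most $-2$, $0$ and $2$ respectively. Hence $N^{\mathfrak g_-}=N_2$.

The module $N^*$ lies in $\mathrm{Pol}^*$, the generalized Verma module of highest weight $(1,0,\dots,0,-1)$. The highest weights of its $\mathfrak g_0$-constituents are
$$(1-r-j,\;r,\;0,\dots,0,\;-r',\;r'+j-1),\qquad r,r',j\ge0,$$
and their dilation weights are $r+r'+2j-2$.

A $\mathfrak g_+$-invariant constituent must have the same infinitesimal character as the module. Adding $(n+1,n,\dots,0)$, this says
$$\{n+2-r-j,\;n+r,\;1-r',\;r'+j-1\}=\{n+2,\;n,\;1,\;-1\}.$$
Therefore $r,r'\in\{0,2\}$, and $j=0$ or $j=n+3-r-r'$. The only solution of weight strictly between $2$ and $2n+2$ is $r=r'=2$, $j=n-1$.

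The corresponding isotypic part of $\mathrm{Pol}$ is generated by the monomials $z_1^2\bar z_2^2w^a\bar w^b$ with $a+b=n-1$. One element of $\mathfrak g_+$ acts by
$$z_1(z\cdot\partial_z+w\partial_w-1)+\tfrac1{2i}\bar w\,\partial_{\bar z_1}.$$
It sends $z_1\bar z_2^2w^a\bar w^b$ to $a\,z_1^2\bar z_2^2w^a\bar w^b$. The conjugate operator with index $2$ similarly produces $b$ times this monomial. Since $a+b\ge1$, all these monomials lie in $\mathfrak g_+\mathrm{Pol}$. A $\mathfrak g_+$-invariant functional of this type is therefore zero. ∎

Put $R^p=H^p(\mathfrak g_-;\mathbb C)$.

**Lemma 9.** *Let $d\ge1$, $q\ge1$ and $p+q\ge2n+1$. Then*
$$\operatorname{Hom}_{\mathfrak g_0}\big(R^p,H^q(\mathfrak g_-;\operatorname{Sym}^dN)\big)$$
*vanishes unless $p=q+2d$. In that case its dimension is at most $\dim\mathrm{Inv}^d\cdot\dim\operatorname{End}_{\mathfrak g_0}R^p$.*

*Proof.* The weights of $R^p$ are at most $p+1$, and those of the target are at least $q+2d$. We may therefore assume $p+1\ge q+2d$. Together with $p+q\ge2n+1$, this gives $p\ge n+d$.

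Take the $d$-th graded symmetric power of the resolution (4) of $N$. Its first term is $\operatorname{Sym}^d\mathfrak g$, in degree $-2d$. Every other term is a sum of direct summands of tensor products $X$ of $d$ factors from $\mathfrak g,\mathfrak w,\overline{\mathfrak w},\mathrm{Pol}$, not all equal to $\mathfrak g$. We claim that
$$\operatorname{Hom}_{\mathfrak g_0}(R^p,H^j(\mathfrak g_-;X))=0\qquad(j\ge1).\tag{7}$$

If $X$ has a factor $\mathrm{Pol}$, this holds because $\mathrm{Pol}$ is cofree. If $X$ has factors $\mathfrak w$ and $\overline{\mathfrak w}$, it follows from (6), because $\mathfrak b$ acts on $\overline{\mathfrak w}$ by the translations $\partial_{\bar z^\alpha}$, for which $\overline{\mathfrak w}$ is cofree.

By symmetry it remains to treat $X=\mathfrak w\otimes X'$, where $X'$ has $d-1$ factors, each equal to $\mathfrak w$ or to $\mathfrak g\subset\mathfrak w$. Note that $\mathfrak g_0\oplus\mathfrak b$ is a parabolic subalgebra of $\mathfrak{gl}(\mathfrak t)$. By the Hochschild–Serre spectral sequence, each constituent of $R^p$ occurs in $H^{p-i}(\mathfrak b;\Lambda^i\mathfrak t^*)$ for some $i\ge p-n\ge d$.

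By (6) and Kostant's theorem for $\mathfrak{gl}(\mathfrak t)$, this constituent can occur in $H^j(\mathfrak g_-;X)$ only if $\Lambda^i\mathfrak t^*$ occurs in $\mathfrak t\otimes X'$. But $\mathfrak t\otimes X'$ lies in a sum of modules
$$\mathfrak t^{\otimes d}\otimes\operatorname{Sym}^{r_1}\mathfrak t^*\otimes\dots\otimes\operatorname{Sym}^{r_{d-1}}\mathfrak t^*.$$
By Pieri's rule, their highest weights, written with respect to $\mathfrak t^*$, have at most $d-1$ positive entries. That of $\Lambda^i\mathfrak t^*$ has $i\ge d$. This proves (7).

The hypercohomology spectral sequence now shows that our space is a subquotient of $\operatorname{Hom}_{\mathfrak g_0}(R^p,H^{q+2d}(\mathfrak g_-;\operatorname{Sym}^d\mathfrak g))$. Kostant's theorem for $\mathfrak g$ finishes the proof. ∎

### 4.4 Proof of Proposition 7

The module $V_1$ has the infinitesimal character of the adjoint representation. So $H^*(V_1)=0$ by Wigner's lemma [BW]. If $n=1$ and $d\ge2$, the complex vanishes for reasons of weight. We may thus assume $d=0$, or $d,n\ge2$.

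Each factor of $V_d$ in the relative complex then has weight at most $2n$. By Lemma 8, $\tau$ and $\beta$ give an isomorphism
$$C^*(\mathfrak g,\mathfrak g_0;V_d)\cong C^*(\mathfrak g,\mathfrak g_0;\operatorname{Sym}^dN).\tag{8}$$
Poincaré duality [BW] now gives $\dim H^{2n}(V_d)=\dim H^{2n+2}(V_d)$.

For modules $X,X'$ we have
$$C^*(\mathfrak g,\mathfrak g_0;X\otimes X')=\big(C^*(\mathfrak g_-;X)\otimes C^*(\mathfrak g_+;X')\big)^{\mathfrak g_0}.$$
Filter by the weight of the first factor. The terms of the differential that mix the two factors raise this weight, so
$$E_1=\big(H^*(\mathfrak g_-;X)\otimes H^*(\mathfrak g_+;X')\big)^{\mathfrak g_0}.\tag{9}$$
For finite-dimensional $X,X'$, Kostant's theorem puts $E_1$ in even degrees, and the spectral sequence degenerates. In particular $\dim\operatorname{End}_{\mathfrak g_0}R^p=b_{2p}(\mathrm{Fl})$.

**Part 1 and an upper bound.** Take $X=\operatorname{Sym}^dN$ and $X'=\mathbb C$. Since $H^p(\mathfrak g_+;\mathbb C)=(R^p)^*$, the terms of (9) are the spaces in Lemma 9. That lemma also holds for $d=0$, directly by Kostant's theorem.

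In total degree $2n+1$, the equation $p=q+2d$ is impossible by parity. Only $q=0$ remains, and this is the last step of the filtration. Transporting by (8) proves part 1.

In total degree $2n+2$, only $p=n+1+d$ remains. So $H^{2n}(V_d)$ and $H^{2n+2}(V_d)$ vanish for $d>n$. For $d\le n$, their common dimension is at most
$$b_{2(n+1+d)}(\mathrm{Fl})\cdot\dim\mathrm{Inv}^d=(n-d+1)\dim\mathrm{Inv}^d.$$

Let $\Phi_i$ be a basis of $\mathrm{Inv}^d$. To prove part 2, it now suffices to show that
$$\sum_i(x+y)\,\rho_i(x,y)\,\Phi_i(\Omega)=0\ \text{ in }H^{2n+2}(V_d),\qquad\deg\rho_i=n-d,$$
forces every $\rho_i$ to vanish.

**Pairing the curvature with itself.** Let $n\ge2$. By the Bianchi identity, the leading term of $\Omega$ is a 2-cocycle with values in $\mathfrak g\otimes N^*$. Applying $\tau$ and $\beta$ gives a 2-cocycle $\Omega'$ with values in $\mathfrak g\otimes N$. Pairing $N^*$ with $N$ gives a class
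$$[\langle\Omega\wedge\Omega'\rangle]=u\otimes\kappa\in H^4(\mathfrak g\otimes\mathfrak g)=H^4(\mathrm{Fl})\otimes(\mathfrak g\otimes\mathfrak g)^{\mathfrak g},$$
where $\kappa$ is the Casimir tensor.

The leading term of this cocycle in (9) is the tensor of the nondegenerate pairing that $\beta$ defines on Chern tensors. It is nonzero, and (9) degenerates. Hence $u\ne0$.

Both $\Omega$ and the flat cochain $x=\sum_{j\ge1}\omega^0_j\wedge\omega^j_0$ lie in the ideal generated by the $n+1$ forms $\omega^j_0$, that is, by $\theta^\alpha$ and $\theta$. Therefore $x^{n+1}\wedge\Omega=0$, and $x^{n+1}u=0$. Likewise $y^{n+1}u=0$.

In $H^*(\mathrm{Fl})$ we have $x^{n+2}=y^{n+2}=0$, while $x^{n+1}y^2$ and $x^2y^{n+1}$ are nonzero. Thus $u$ is a nonzero multiple of $xy$.

**Conclusion.** The form $\kappa$ induces a nondegenerate pairing on $\mathrm{Inv}^d$. Multiply the assumed relation by $\Psi(\Omega')$, with $\Psi$ running through the basis dual to the $\Phi_i$, and pair the coefficients. This gives
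$$(x+y)(xy)^d\rho_i=0\quad\text{in }H^*(\mathrm{Fl})$$
for each $i$. For $d=0$ this is just the assumed relation.

The variety $\mathrm{Fl}$ is a divisor of class $x+y$. So for $\rho,\rho'$ of degree $n-d$, the number $\int_{\mathrm{Fl}}(x+y)(xy)^d\rho\rho'$ is the coefficient of $(xy)^{n-d+1}$ in $(x+y)^2\rho\rho'$. In oppositely ordered monomial bases, this pairing has the tridiagonal matrix with entries $1,2,1$. Its determinant is $n-d+2\ne0$. Hence $\rho_i=0$. ∎

### 4.5 Proof of Theorem C

Take $b$ from Lemma 6, and suppose its coefficients lie in $\mathfrak m^d$. By (5) and Proposition 7, its leading term is cohomologous to a horizontal top form with a $\mathfrak g_+$-invariant coefficient. By §4.1(c), this is the leading term of $W\,dv$ for a local CR invariant $W$.

The form $W\,dv$ is closed in $B$. Subtracting it and an exact element of $B$ leaves a closed form with coefficients in $\mathfrak m^{d+1}$. The process terminates because $B$ is finite-dimensional. Pulling back by $j^1\theta$ proves the theorem. ∎

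**Corollary 10.** *Every closed form in $B_0^{2n+2}$ is exact in $B$.*

*Proof.* By Proposition 7(2), its leading term is cohomologous to that of $(x+y)P=d(\eta\wedge P)$ for some $P\in\mathcal P_d$. Subtract and induct on $d$. ∎

## 5. Secondary invariants

The idea is that a secondary invariant has a biholomorphically invariant Euler–Lagrange expression. The obstruction to finding an invariant Lagrangian for it is a Gelfand–Fuchs class. The use of Lie algebra cohomology for invariant variational problems follows [AP].

### 5.1 Two jet spaces

Let $\mathcal J$ be the space of infinite jets of pairs $(M,\theta)$, where $M\subset\mathbb C^{n+1}$ is a strictly pseudoconvex hypersurface. Let $\mathcal B$ be the complex of finite-order forms on $\mathcal J$ that are invariant under local biholomorphisms and constant rescalings of $\theta$.

Let $\mathcal J_0$ be the space of jets of $M$ alone. Let $\mathcal B_0$ be the complex of forms on $\mathcal J_0$ that are invariant under biholomorphisms with constant Jacobian.

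The form $dz^1\wedge\dots\wedge dz^n\wedge dw$ volume-normalizes a pseudo-Einstein contact form $\theta_M$. Every jet of a pseudo-Einstein structure arises in this way. The section $M\mapsto(M,\theta_M)$ gives a restriction map $\mathcal B\to\mathcal B_0$.

**Lemma 11.** *In degrees at most $2n+2$, the Chern–Weil map gives*
$$H^*(\mathcal B)=\mathbb C[c_1,\dots,c_n],\qquad H^*(\mathcal B_0)=\mathbb C[c_2,\dots,c_n],$$
*with $c_i$ in cohomological degree $2i$. Restriction is reduction modulo $c_1$.*

*Proof.* By §4.1(b), the $G_0$-frame bundle of $\mathcal J$ is a product $\Gamma\times\mathbb R_+\times\Sigma$. Here $\Gamma$ is the space of formal holomorphic charts, $\mathbb R_+$ records the scale, and $\Sigma$ is the vector space of normal forms of $(M,\theta)$.

Similarly, the frame bundle of $\mathcal J_0$ is $\Gamma_0\times\Sigma_0$, using charts with constant Jacobian. To construct $\Sigma_0$, choose in positive weights a $G_0$-invariant complement to the deformations produced by fields of constant divergence. No nonzero element of $\mathfrak g_+$ has constant divergence, so normalization order by order exists and is unique.

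The linear contractions of $\Sigma$ and $\Sigma_0$ commute with $G_0$. Hence the two cohomologies are $H^*(\mathfrak l,\mathfrak g_0)$, with
$$\mathfrak l=\widehat{\mathfrak w}\oplus\widehat{\mathfrak w}\oplus\mathbb C\qquad\text{and}\qquad\mathfrak l=\widehat{\mathfrak w}_c\oplus\widehat{\mathfrak w}_c$$
respectively. Here $\widehat{\mathfrak w}$ is the algebra of formal vector fields in $n+1$ variables, and $\widehat{\mathfrak w}_c$ is its subalgebra of constant divergence.

By [GF], the $\mathfrak{gl}_{n+1}$-basic cochains of $\widehat{\mathfrak w}$ are the Chern polynomials of degree at most $n+1$, and $H^j(\widehat{\mathfrak w})=0$ for $0<j\le2n+2$.

Restriction of basic cochains to $\widehat{\mathfrak w}_c$ is onto, by complete reducibility, and its kernel is generated by the first Chern form. To see the last point, let $\sigma$ be a permutation without fixed points, and evaluate on the fields $\partial_i$ and $z_i^2\partial_{\sigma(i)}$. This detects exactly the product of traces with the cycle type of $\sigma$. The Hochschild–Serre spectral sequence for $\mathfrak{gl}_{n+1}$ then shows that, in degrees at most $2n+2$, $H^*(\widehat{\mathfrak w}_c)$ is spanned by $1$ and the divergence.

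In both cases $H^*(\mathfrak l)$ is therefore, in this range, the exterior algebra on the characters of $\mathfrak l$. Put $S=(\operatorname{Sym}\mathfrak g_0^*)^{\mathfrak g_0}$. In the spectral sequence $S\otimes H^*(\mathfrak l)\Rightarrow H^*(\mathfrak l,\mathfrak g_0)$, each character transgresses to its restriction to $\mathfrak g_0$.

The scale character restricts to a nonzero multiple of $x+y$. The two divergences restrict to nonzero multiples of $x$ and $y$. The answers are thus $S/(x+y)$ and $S/(x,y)$. The first is the ring of invariants of $\mathfrak u(n)$, in which $x-y$ is a nonzero multiple of $c_1$. ∎

Horizontal forms in $\mathcal B$ are natural pseudohermitian forms, and those in $\mathcal B_0$ are their restrictions. Indeed, the weight-preserving map $\Sigma_0\to\Sigma$ has injective differential at $0$: if $\operatorname{Re}\operatorname{div}\xi$ vanishes on $Q$, then $\operatorname{div}\xi$ is constant. It therefore induces a surjection of polynomial rings.

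Moving $M$ along $JT$, where $T$ is the Reeb field, splits the tangent spaces of $\mathcal J$ naturally. The summands are $TM$ and the jets of two arbitrary functions, the displacement of $M$ and the variation of $\log\theta$. For $\mathcal J_0$ only the first function occurs.

Filter either complex by contact degree. By Lemma 5, the rows of positive contact degree are exact below the top horizontal degree. As in the ordinary variational bicomplex [An], this gives, for both complexes,
$$H^{2n+1}=\frac{\{\text{natural null Lagrangians}\}}{\{\text{natural divergences}\}},\qquad H^{2n+2}=\frac{\{\text{natural locally variational source forms}\}}{\{\mathrm{EL}(\lambda):\lambda\text{ a natural Lagrangian}\}}.$$
Here $\mathrm{EL}$ is the Euler–Lagrange operator. A closed $(2n+2)$-form corresponds to the source form obtained from its part of contact degree one by integration by parts.

### 5.2 Proof of Theorem D

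**The map.** Let $I$ be secondary, and regard $\lambda=I\,dv$ as a Lagrangian in $\mathcal B_0$. If $\psi$ is biholomorphic near a closed hypersurface $M$, then $\psi^*\theta_{\psi(M)}$ is pseudo-Einstein. So $\int_M\lambda=\int_{\psi(M)}\lambda$.

Every finite jet occurs on a closed strictly pseudoconvex hypersurface. Taking for $\psi$ the flows of polynomial holomorphic fields shows that $\mathrm{EL}(\lambda)$ is invariant under all local biholomorphisms. Its pullback to $\mathcal J$ therefore defines a class in $H^{2n+2}(\mathcal B)$.

This class restricts to zero in $\mathcal B_0$, where it has the Lagrangian $\lambda$. By Lemma 11 it equals $c_1P_I$ for a unique $P_I\in\mathbb C[c_1,\dots,c_n]_n$.

**The kernel.** Local CR invariants and divergences have $P_I=0$, since their source forms have Lagrangians in $\mathcal B$.

Conversely, suppose $P_I=0$. Then the pullback of $\mathrm{EL}(\lambda)$ equals $\mathrm{EL}(\lambda')$ for a natural pseudohermitian Lagrangian $\lambda'$. Its variational derivative with respect to $\theta$ is zero. By Theorem C, $\lambda'$ equals $W\,dv$ modulo a divergence, with $W$ a local CR invariant.

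Now $\lambda-W\,dv$ is a null Lagrangian in $\mathcal B_0$. It is a divergence, because $H^{2n+1}(\mathcal B_0)=0$.

**Construction of invariants.** Restricted to $\mathfrak u(n)$, the polynomials $x,y$ and the invariants of $\mathfrak g$ generate all Chern polynomials. Every Chern polynomial of degree $n$ is therefore represented by a form $P\in\sum_d\mathcal P_d$. By Corollary 10 there is $\mu\in B^{2n+1}$ with
$$d\mu=(x-y)P.$$

A pseudo-Einstein form $\theta$ determines a flat connection on the canonical circle bundle, whose parallel sections are the closed sections normalizing $\theta$. On the pullback of that bundle to $\mathcal G/U(n)$, a constant multiple of $\omega^0_0+\omega^{n+1}_{n+1}$ defines a second connection. Their suitably normalized difference is a 1-form $\varphi_\theta$ with $d\varphi_\theta=x-y$. Define
$$\lambda_P=(j^1\theta)^*(\varphi_\theta\wedge P-\mu).\tag{10}$$

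The form in parentheses is closed, so its integral is the same over all sections of $\mathcal G/U(n)\to M$. Another pseudo-Einstein form changes $\varphi_\theta$ by a closed 1-form $\alpha$ on $M$. It therefore changes $\int_M\lambda_P$ by $\int_M[\alpha]\cup P(T^{1,0}M)$.

Takeuchi [T] proved that on a closed CR manifold with $n\ge2$, every real Chern monomial of degree $r$ with $2r\ge n+2$ vanishes. This applies to $r=n$. For $n=1$, $c_1$ vanishes because the canonical bundle is flat. Thus $\lambda_P$ is secondary.

**Surjectivity.** It remains to compute the class of $\mathrm{EL}(\lambda_P)$. On $\mathcal J$ and its frame bundle, $\mu$ and $\omega$ are defined along the directions in which $M$ is fixed. Use the natural splitting of §5.1 to extend them to a form $\widetilde\mu$ and a connection $\widetilde\omega$. Let $\widetilde x,\widetilde y,\widetilde P$ be the corresponding Chern–Weil forms, and put
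$$\Theta=(\widetilde x-\widetilde y)\widetilde P-d\widetilde\mu\in\mathcal B^{2n+2}.$$
This form is closed, and its class is a fixed nonzero multiple of $c_1P$.

It vanishes along the directions in which $M$ is fixed. Hence its source form has no component in the variation of $\theta$. By the Helmholtz condition, the source form is then independent of $\theta$. It is thus the pullback of its restriction to $\mathcal J_0$.

Over $\mathcal J_0$, the canonical bundle is trivialized by $dz^1\wedge\dots\wedge dz^n\wedge dw$. So $\varphi_\theta$ extends to a form $\widetilde\varphi$ with $d\widetilde\varphi=\widetilde x-\widetilde y$, and
$$\Theta|_{\mathcal J_0}=d(\widetilde\varphi\wedge\widetilde P-\widetilde\mu).$$
The horizontal part of this primitive is $\lambda_P$, so the restricted source form is $\mathrm{EL}(\lambda_P)$. Our map therefore sends $\lambda_P$ to a fixed nonzero multiple of $P$. It is onto, and Theorem D is proved. ∎
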